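\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Note}{Note}
\newtheorem{Ex}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hyp}{{\mathbb H}}
\newcommand{\Hil}{{\mathcal H}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\ori}{\mathrm{or}}

\begin{document}

\title[Maximal Representations in Infinite Codimension]{Maximal Surfaces and Maximal Representations in Infinite Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every maximal representation of a closed surface group into $O(2,\infty)$ is Anosov, hence faithful and discrete, and acts cocompactly on a unique maximal surface. To do so we solve the asymptotic Plateau problem in pseudo-hyperbolic spaces with infinitely many timelike directions.
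\end{abstract}
\maketitle
\tableofcontents

Let $\Hil$ be an infinite-dimensional real Hilbert space and $p\geq2$. Give $E=\R^p\oplus\Hil$ the form $\la x,y\ra=x_+\cdot y_+-x_-\cdot y_-$, with isometry group $O(p,\infty)$, and let $\Hyp^{p,\infty}$ be the quadric $\la x,x\ra=-1$. For $p=2$, let $O^+(2,\infty)$ be the subgroup that preserves the orientation of positive definite planes.

Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic surface $S$. A representation $\rho:\Gamma\to O^+(2,\infty)$ determines an oriented plane bundle over $S$, the positive part of the associated flat bundle. Its Euler number satisfies $|\eu(\rho)|\leq|\chi(S)|$, and $\rho$ is called {\it maximal} if equality holds. Our main result describes the geometry of these representations:

\begin{Thm}\label{t:1}
Let $\rho:\Gamma\to O^+(2,\infty)$ be maximal. After $\rho$ is multiplied by a homomorphism $\Gamma\to\{\pm1\}$, the following hold.
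\begin{enumerate}
\item[(i)] $\Gamma$ preserves a complete maximal spacelike surface $M\subset\Hyp^{2,\infty}$, and acts on it freely, properly discontinuously and cocompactly. The only complete maximal surfaces preserved up to sign are $\pm M$.
\item[(ii)] There is an equivariant homeomorphism $\xi$ from $\partial\Gamma$ onto the circle of null rays bounding $M$, and $\la\xi(a),\xi(b)\ra<0$ for $a\neq b$.
\item[(iii)] $\rho$ is Anosov: there are $c,C>0$ such that the two largest singular values satisfy
\[
\frac{\sigma_1(\rho(\gamma))}{\sigma_2(\rho(\gamma))}\geq e^{c|\gamma|-C}\qquad\qquad\mbox{for all }\gamma\in\Gamma,
\]
where $|\gamma|$ is the word length. In particular, $\rho$ is faithful and its orbit maps to the symmetric space of $O(2,\infty)$ are quasi-isometric embeddings.
\end{enumerate}
Conversely, if $\Gamma$ acts through $\rho:\Gamma\to O^+(2,\infty)$ properly discontinuously on a complete spacelike surface, then $\rho$ is maximal.
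\end{Thm}

The surface is supplied by the following result, which holds in every dimension:

\begin{Thm}\label{t:2}
Let $\varphi$ be a $1$-Lipschitz map from $S^{p-1}$ to the unit sphere of $\Hil$ with $\varphi(-\theta)\neq-\varphi(\theta)$ for all $\theta$. Then the graph of $\varphi$ is the boundary at infinity of exactly one complete maximal spacelike $p$-dimensional submanifold of $\Hyp^{p,\infty}$.
\end{Thm}

Theorem \ref{t:2} rests on a gradient estimate, Proposition \ref{p:tilt}, whose constant does not depend on the codimension. It bounds a tilt function in terms of height functions. This scheme is due to Bartnik \cite{Bar} for hypersurfaces and was taken up in higher codimension in \cite{GK}. The constants there depend on the number of timelike directions, so we obtain the bound by a different argument.

In finite dimensions, maximal representations are faithful and discrete by the work of Burger, Iozzi and Wienhard \cite{BIW}, and the Anosov property originates in \cite{BILW}. The invariant maximal surface was found for $SO_0(2,n)$ by Collier, Tholozan and Toulisse \cite{CTT}. The asymptotic Plateau problem was solved in codimension one in \cite{BS}, for surfaces in \cite{LTW}, and in every finite signature by Seppi, Smith and Toulisse \cite{SST}. We use the last result as an input.

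Maximal representations in infinite dimensions were introduced by Duchesne, L\'ecureux and Pozzetti \cite{DLP}. For the unitary groups of index at most two they proved that such representations preserve a finite-dimensional totally geodesic subspace. For the real group of index two they showed, with a one-holed torus, that this fails. As far as we know, it has remained open whether maximal representations in $O(2,\infty)$ are discrete, faithful or Anosov. Theorem \ref{t:1} settles this for closed surfaces. Surfaces with boundary are not treated here. For index one, convex cocompact representations have been studied by Xu \cite{Xu}.

The finite-dimensional proofs use Zariski closures, compactness of the Shilov boundary, or Higgs bundles of finite rank, none of which is available here. We keep from \cite{BIW} the idea that maximality forces monotonicity at infinity. We implement it with Thurston's smearing \cite{Thu} in an ultrapower of $E$. The resulting circle is filled using Theorem \ref{t:2}, and the dynamics on the filling then shows that the circle lay in $E$ all along.

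Section \ref{s:ex} gives examples. Sections \ref{s:graphs} to \ref{s:plateau} deal with maximal submanifolds and end with the proof of Theorem \ref{t:2}. Sections \ref{s:area} and \ref{s:circle} construct the invariant circle, and Section \ref{s:proof} proves Theorem \ref{t:1}.

\section{Representations in infinite dimensions}\label{s:ex}

\begin{Ex}[Finite-Dimensional Representations]
The sum of a maximal representation in $SO_0(2,n)$ and an orthogonal representation on a Hilbert space is maximal. The surface $M$ of Theorem \ref{t:1} is then the one found in \cite{CTT}.
\end{Ex}

\begin{Ex}[Surfaces of Constant Curvature]
Fix $1<t<2$. The Fourier coefficients of $|1-e^{i\theta}|^{2t}$ are summable and satisfy
\[
c_0>0,\qquad c_{-k}=c_k,\qquad c_{k+1}=\frac{k-t}{k+1+t}\,c_k .
\]
Thus $c_{\pm1}<0$ and all the others are positive. Hence there is a curve of unit vectors $u(\theta)$, spanning a dense subspace of a Hilbert space $\Hil$, such that $\xi(\theta)=(\cos\theta,\sin\theta)+u(\theta)$ satisfies
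\[
\la\xi(\theta),\xi(\theta')\ra=-\frac{|e^{i\theta}-e^{i\theta'}|^{2t}}{2|c_1|}.
\]
These vectors span a dense subspace of $E=\R^2\oplus\Hil$. For a M\"obius transformation $g\in G=PSL(2,\R)$ of the circle, the map
\[
\pi_t(g)\,\xi(\theta)=|g'(\theta)|^{-t}\,\xi(g\theta)
\]
preserves all these products, and so extends to an element of $O^+(2,\infty)$. These are the representations of index two studied by Delzant and Py \cite{DP}; see also \cite{MP}.

The rotation subgroup $K\subset G$ acts on $\R^2\subset E$ in the standard way. The equivariant family of planes $gK\mapsto\pi_t(g)\R^2$ is therefore isomorphic to $G\times_K\R^2=T\Hyp^2$. So {\it the restriction of $\pi_t$ to any closed surface group $\Gamma\subset G$ is maximal}.

The curve $\xi$ satisfies the hypothesis of Theorem \ref{t:2}, and the surface $M$ that it bounds is $G$-invariant by uniqueness. It lies in no finite-dimensional subspace. Its point $x_0$ over $0\in\R^2$ is fixed by $K$, and $f(gK)=-\la\pi_t(g)x_0,\xi(\theta)\ra$ is a positive multiple of the $(-t)$-th power of the Poisson kernel. Thus the orbit map $\Hyp^2\to M$ is a homothety and $\triangle_{\Hyp^2}f=t(t+1)f$. Since $\triangle_Mf=2f$ by (\ref{e:hess}) below, $M$ has constant curvature $-2/(t(t+1))$.
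\end{Ex}

\begin{Note}
The introduction of the arXiv version of \cite{DLP} reports that the Toledo invariant of the representations of \cite{DP} vanishes. The computation above gives the opposite conclusion. It agrees with the endpoints $t=1$ and $t=2$, where the same kernel yields the irreducible representations of $G$ in $SO_0(2,1)$ and $SO_0(2,3)$, both of which are maximal. Nothing below depends on this example.
\end{Note}

\section{Spacelike graphs}\label{s:graphs}

We write $|x|$ for the Hilbert norm on $E$. The space $\Hil$ need not be separable. A {\it positive plane} is a $p$-dimensional subspace on which the form is positive definite.

We use the following standard facts \cite{Bog}. For each positive plane $P$ we have $E=P\oplus P^\perp$, the space $P^\perp$ is a Hilbert space for $-\la\cdot,\cdot\ra$, and the resulting norm on $E$ is equivalent to $|\cdot|$. Isotropic subspaces project injectively to $P$. The positive planes are the graphs of the linear maps $T:\R^p\to\Hil$ with $\|T\|<1$. They form a contractible space $\X$, the symmetric space of $O(p,\infty)$.

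Each null ray contains exactly one vector $\theta+u$ with $\theta\in\R^p$ and $u\in\Hil$ of unit length, and we identify the ray with this vector. For the spherical distances,
\begin{equation}\label{e:pair}
\la\theta+u,\theta'+u'\ra=\cos d(\theta,\theta')-\cos d(u,u').
\end{equation}

\begin{Def}
A {\it non-positive sphere} is the graph $\Lambda=\{\theta+\varphi(\theta)\}$ of a $1$-Lipschitz map $\varphi$ from $S^{p-1}$ to the unit sphere of $\Hil$. It is {\it admissible} if it contains no pair of opposite rays, that is, if
\[
\kappa(\Lambda)=\tfrac18\min_\theta|\varphi(\theta)+\varphi(-\theta)|^2>0 .
\]
\end{Def}

By (\ref{e:pair}) and invariance of domain, the non-positive spheres are exactly the sets of null rays homeomorphic to $S^{p-1}$ on which all products are non-positive. Both notions are therefore invariant under $O(p,\infty)$.

\begin{Lem}\label{l:sphere}
Let $\Lambda$ be an admissible sphere.
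\begin{enumerate}
\item[(a)] Every null ray $\eta$ satisfies $\max_{\xi\in\Lambda}|\la\xi,\eta\ra|\geq\kappa(\Lambda)$.
\item[(b)] If a null ray $\eta$ satisfies $\la\xi,\eta\ra\leq0$ for all $\xi\in\Lambda$, then $\eta\in\Lambda$.
\item[(c)] There is a unit vector $e\in\Hil$ with $\varphi\cdot e>0$ on $S^{p-1}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Let $\eta=\theta+u$. Its products with the points of $\Lambda$ over $\theta$ and $-\theta$ are
\[
\tfrac12|\varphi(\theta)-u|^2\qquad\mbox{and}\qquad-\tfrac12|\varphi(-\theta)+u|^2 .
\]
The triangle inequality gives (a), and the first expression gives (b).

If (c) fails, then $0$ lies in the closed convex hull of the compact set $\varphi(S^{p-1})$, so $\int\varphi\,d\mu=0$ for some probability measure $\mu$. Integrating $\varphi(\theta)\cdot\varphi(\theta')\geq\theta\cdot\theta'$ in both variables gives $\int\theta\,d\mu=0$. Integrating in $\theta$ alone then shows that equality holds for all $\theta'$ and all $\theta$ in the support of $\mu$. Taking $\theta'=-\theta$ contradicts admissibility.
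\end{proof}

From now on a {\it spacelike submanifold} is a smooth immersion $x:M\to\Hyp^{p,\infty}$ of a connected $p$-manifold whose induced metric $g$ is positive definite. The following description is the same as in finite dimensions \cite{SST}.

\begin{Prop}\label{p:graph}
A complete spacelike submanifold is a graph
\[
x(y)=y+\sqrt{1+|y|^2}\;u(y),\qquad y\in\R^p,\quad u(y)\in\Hil,\quad|u(y)|=1 .
\]
Identify $\R^p$ with an open hemisphere by central projection. Then $u$ is $1$-Lipschitz, and its boundary values define a non-positive sphere $\partial M$, the set of limits of the rays through points of $M$. Moreover, $M$ meets $P^\perp$ in exactly one point for each positive plane $P$.
\end{Prop}
\begin{proof}
In the coordinates $(y,u)$ the metric of $\Hyp^{p,\infty}$ is $g_0-(1+|y|^2)|du|^2$, where $g_0$ is the hyperbolic metric on $\R^p$. The projection $M\to(\R^p,g_0)$ is thus a local diffeomorphism which does not decrease lengths. By completeness it is a covering, hence a diffeomorphism. Since $g_0/(1+|y|^2)$ is the metric of the hemisphere, $u$ is $1$-Lipschitz and extends to the equator. The last claim is the graph property for the splitting $P\oplus P^\perp$.
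\end{proof}

The second fundamental form is defined by $\mathrm{Hess}\,x=g\,x+\II$. It takes values in the normal bundle, which is negative definite and which we measure with $-\la\cdot,\cdot\ra$. The submanifold is {\it maximal} if $\II$ is trace-free, that is, if
\begin{equation}\label{e:hess}
\triangle x=p\,x .
\end{equation}
The Gauss equation then gives $\mathrm{Ric}\geq-(p-1)g$.

\section{The gradient estimate}\label{s:grad}

In this section $M$ is complete and maximal, and $C_p$ denotes constants that depend only on $p$.

\begin{Prop}\label{p:curv}
The second fundamental form satisfies $|\II|^2\leq p^3$.
\end{Prop}
\begin{proof}
We follow Ishihara \cite{Ish}. At each point the values of $\II$ span a space of dimension at most $p^2$. Let $A_\alpha$ be the components of $\II$ in an orthonormal basis of this space. The Gauss, Codazzi and Ricci equations give, exactly as in finite codimension,
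\[
\tfrac12\triangle|\II|^2=|\nabla\II|^2-p|\II|^2+\sum_{\alpha,\beta}\big(\mathrm{tr}\,A_\alpha A_\beta\big)^2+\sum_{\alpha,\beta}\big|[A_\alpha,A_\beta]\big|^2\geq p^{-2}|\II|^4-p|\II|^2 .
\]
On a complete manifold with Ricci curvature bounded below, a non-negative solution of $\triangle w\geq aw^2-bw$ with $a,b>0$ is at most $b/a$ \cite{CY}.
\end{proof}

For $a\in E$ define the {\it height function} $f_a=-\la x,a\ra$ on $M$, so that $\triangle f_a=pf_a$.

\begin{Prop}\label{p:height}
Suppose that $\Lambda=\partial M$ is admissible, and let $e$ be as in Lemma \ref{l:sphere}. Then $M$ lies in the closed convex cone generated by $\Lambda$. If $a\in\Lambda$ or $a=e$, then
\[
f_a>0\qquad\mbox{and}\qquad|\nabla f_a|\leq C_pf_a .
\]
\end{Prop}
\begin{proof}
Let $a$ be any vector with $\la a,\xi\ra\leq0$ for all $\xi\in\Lambda$. For $\epsilon>0$, the vector $a+\epsilon e$ has negative product with all of $\Lambda$, so $f_{a+\epsilon e}>0$ outside a compact set. A solution of $\triangle f=pf$ has no negative minimum, so $f_{a+\epsilon e}\geq0$, and hence $f_a\geq0$. The first claim now follows from the Hahn--Banach theorem.

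If $a\in\Lambda$ or $a=e$, then $a$ is not orthogonal to $\Lambda$, by Lemma \ref{l:sphere}. Thus $f_a\not\equiv0$, and $f_a>0$ by the strong maximum principle. The function $f_a\cos(\sqrt p\,s)$ is positive and harmonic on $M\times\{|s|<\pi/(2\sqrt p)\}$, where $\mathrm{Ric}\geq-(p-1)$. The local gradient estimate of Cheng and Yau \cite{CY}, applied at $s=0$, gives the last inequality.
\end{proof}

In finite dimensions the sharp constant for $a\in\Lambda$ is known \cite{LT} \cite{MV}, but we do not need it.

\begin{Def}
The {\it tilt} of $M$ at $x$ is
\[
v(x)=\max\{|X_+|\;:\;X\in T_xM,\ \la X,X\ra=1\}.
\]
\end{Def}

If $T_xM$ is the graph of $T$, then $v^{-2}=1-\|T\|^2$, and the vectors orthogonal to $T_xM$ are those of the form $T^*w+w$. Hence tangent vectors $X$ and normal vectors $\nu$ satisfy
\begin{equation}\label{e:frames}
\la X,X\ra\leq|X_+|^2\leq v^2\la X,X\ra,\qquad|X|^2\leq2|X_+|^2,\qquad|\nu|^2\leq-2v^2\la\nu,\nu\ra .
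\end{equation}

\begin{Prop}\label{p:tilt}
If $\Lambda=\partial M$ is admissible, then
\[
v(x)\leq\frac{1+C_p|x|}{\kappa(\Lambda)}\qquad\qquad\mbox{for all }x\in M .
\]
\end{Prop}
\begin{proof}
Let $X$ be a unit tangent vector that realizes $v$. Write $X=v\,\theta+\sqrt{v^2-1}\,u$ with $|\theta|=|u|=1$, and let $\eta$ be the null ray $\theta+u$. Then $X-v\eta$ lies in $\Hil$ and has norm at most one. For every $\xi\in\Lambda$, Proposition \ref{p:height} gives
\[
v\,|\la\eta,\xi\ra|\leq1+|\la X,\xi\ra|\leq1+|\nabla f_\xi|\leq1+C_pf_\xi\leq1+\sqrt2\,C_p|x| .
\]
Now choose $\xi$ by Lemma \ref{l:sphere}(a).
\end{proof}

\section{The Plateau problem}\label{s:plateau}

We use the following finite-dimensional result \cite[Theorem A]{SST}: {\it if $\varphi$ takes values in a finite-dimensional subspace $\Hil_0$ and its graph is admissible, then the graph bounds a complete maximal submanifold contained in $\R^p\oplus\Hil_0$.} Admissible spheres are called non-negative there.

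\begin{proof}[Proof of Theorem \ref{t:2}]
Let $\Lambda$ be the graph of $\varphi$, and choose $e$ and $c>0$ with $\varphi\cdot e\geq2c$.

We first approximate the boundary. As $|\varphi+e/n|>1$ on the compact set $S^{p-1}$, there are orthogonal projections $\Pi_n$ of finite rank such that $\psi_n=\Pi_n(\varphi+e/n)$ has norm at least one and converges uniformly to $\varphi$. Radial projection to the unit sphere is $1$-Lipschitz outside the unit ball, so $\varphi_n=\psi_n/|\psi_n|$ is $1$-Lipschitz. For large $n$ its graph $\Lambda_n$ has $\kappa(\Lambda_n)\geq\kappa(\Lambda)/2$, and $\varphi_n\cdot e\geq c$. We discard the other $n$. Let $M_n$ be the complete maximal submanifold bounded by $\Lambda_n$, written as a graph $x_n$, $u_n$ as in Proposition \ref{p:graph}.

The closed convex hull $\mathcal K$ of the images of all the $\varphi_n$ is compact, and $w\cdot e\geq c$ on $\mathcal K$. By Proposition \ref{p:height}, every $u_n$ takes values in the compact set $\{w/|w|:w\in\mathcal K\}$. By the Arzel\`a--Ascoli theorem, a subsequence converges uniformly on the closed hemisphere to a map $u$ with boundary values $\varphi$ and $u\cdot e\geq c$.

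Next we bound derivatives on a fixed ball in $\R^p$, dropping the index $n$. By Proposition \ref{p:tilt} and (\ref{e:frames}), the matrices $g_{ij}=\la\partial_ix,\partial_jx\ra$ and their inverses are uniformly bounded, and so is $|\partial_ix|$. By Proposition \ref{p:curv} and (\ref{e:frames}), so is the Hilbert norm of $\II_{ij}$. In the identity
\[
\partial_i\partial_jx=\Gamma_{ij}^k\partial_kx+g_{ij}x+\II_{ij}
\]
the $\R^p$-component of the left hand side vanishes. This bounds the $\Gamma^k_{ij}$, and then the identity bounds $|\partial_i\partial_jx|$. Its trace shows that $g^{ij}\Gamma_{ij}^k=-p\,y^k$, so (\ref{e:hess}) reads
\[
g^{ij}\partial_i\partial_jx+p\,y^k\partial_kx=p\,x ,
\]
with uniformly Lipschitz coefficients.

Apply the interior Schauder estimates to $x\cdot w$ and take the supremum over unit vectors $w\in E$. This bounds $x$ in $C^{2,\alpha}$ for the Hilbert norm, hence $g_{ij}$ in $C^{1,\alpha}$, and by iteration all derivatives of $x$. By interpolation the $x_n$ converge smoothly on compact sets. The limit is a maximal spacelike graph $M$ with boundary $\Lambda$. The inequality $|\nabla\log f_e|\leq C_p$ passes to the limit, and $f_e\geq c\sqrt{1+|y|^2}$. So $M$ carries a proper Lipschitz function and is complete.

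For uniqueness we use the two-point function of \cite{CTT} \cite{LTW} \cite{SST}. Let $M$ and $M'$ be complete and maximal with boundary $\Lambda$, and put $B(x,x')=\la x,x'\ra$ on $M\times M'$. Both submanifolds lie in the cone generated by $\Lambda$, so $B\leq0$. By Proposition \ref{p:curv}, the complete manifold $M\times M'$ has bounded sectional curvature. Omori's maximum principle \cite{Omo} therefore gives, for each $\epsilon>0$, a point where $B\geq\sup B-\epsilon$ and $\mathrm{Hess}\,B\leq\epsilon$.

Orthogonal projection from one positive plane to another does not decrease lengths. So at this point there are orthonormal bases $X_i$ of $T_xM$ and $X_i'$ of $T_{x'}M'$ with $\la X_i,X_i'\ra\geq1$. By (\ref{e:hess}),
\[
2p\,\epsilon\geq\sum_i\mathrm{Hess}\,B\big((X_i,X_i'),(X_i,X_i')\big)=2pB+2\sum_i\la X_i,X_i'\ra\geq2p(B+1).
\]
Hence $B\leq-1$ everywhere. Given $x\in M$, let $x'$ be the point of $M'$ in $(T_xM)^\perp$. Then $x$ and $x'$ are unit vectors of a negative definite space with $\la x,x'\ra\leq-1$, so $x=x'$. Thus $M=M'$.
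\end{proof}

\section{The area cocycle}\label{s:area}

From now on $p=2$. Extend the form complex bilinearly, and put $h(Z,Z')=\la Z,\overline{Z'}\ra$ and $\varepsilon=(e_1+ie_2)/\sqrt2$, where $e_1,e_2$ is the standard basis of $\R^2$. A positive plane with oriented orthonormal basis $a,b$ is determined by the complex line through $a+ib$. We represent this line by its unique vector of the form
\[
Z=\varepsilon+\zeta\bar\varepsilon+w,\qquad w\in\Hil\otimes{\mathbb C},\qquad2\zeta=w\cdot w .
\]
Then $h(Z,Z')=1+\zeta\overline{\zeta'}-w\cdot\overline{w'}$, and $\X$ is given by $|\zeta|<1$ and $h(Z,Z)>0$.

Write $w=e^{i\phi}(su+itu')$ with $u,u'$ orthonormal and $s\geq t\geq0$. Then
\[
|\zeta|=\tfrac12(s^2-t^2),\qquad h(Z,Z)=\big(1-\tfrac12(s+t)^2\big)\big(1-\tfrac12(s-t)^2\big),
\]
so $\X=\{s+t<\sqrt2\}$. This set is preserved by $w\mapsto\lambda w$ for $|\lambda|\leq1$. A point of its closure with $|\zeta|=1$ has $t=0$ and $s=\sqrt2$, and so equals
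\begin{equation}\label{e:shilov}
Z=\sqrt2\,e^{i\phi}\,\big((\cos\phi,\sin\phi)+u\big),
\end{equation}
a complex multiple of a real null vector.

The matrix of products between oriented orthonormal bases of two positive planes has positive determinant. If $h(Z,Z')$ vanished, this matrix would be symmetric and trace-free, which is impossible. So $h\neq0$ on $\X\times\X$. Applying this to $\lambda w$ and $w'$, we find that
\[
1-\lambda\,w\cdot\overline{w'}+\lambda^2\zeta\overline{\zeta'}=(1-\lambda\lambda_1)(1-\lambda\lambda_2)\qquad\mbox{with}\quad|\lambda_1|,|\lambda_2|<1 .
\]

\begin{Def}
For $Z,Z',Z''\in\X$ set
\begin{align*}
\alpha(Z,Z')&=\mathrm{Arg}(1-\lambda_1)+\mathrm{Arg}(1-\lambda_2),\\
c(Z,Z',Z'')&=\alpha(Z,Z')+\alpha(Z',Z'')+\alpha(Z'',Z).
\end{align*}
\end{Def}

The function $\alpha$ is a continuous, antisymmetric branch of $\arg h$. Since $\lambda_1\lambda_2=\zeta\overline{\zeta'}$, one of the $\lambda_i$ has modulus at most $|\zeta|^{1/2}$. Hence
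\begin{equation}\label{e:m}
|\alpha(Z,Z')|\leq\pi-m(Z),\qquad\qquad m(Z)=\arccos|\zeta|^{1/2}>0 .
\end{equation}
The phase $e^{ic}$ is invariant under $O^+(2,\infty)$, and $c$ is continuous and vanishes on the diagonal, so $c$ is invariant. Moving $Z$ to $\varepsilon$, where $\alpha(\varepsilon,\cdot)=0$, shows that $|c|<\pi$.

This is the classical K\"ahler cocycle. It is the integral over the geodesic triangle of the curvature of the tautological plane bundle \cite{DT} \cite{CO}, computed in any finite-dimensional subspace that contains the three planes. On the positive planes of $\R^{2,1}$ it is, for one choice of orientation, the signed hyperbolic area $A$.

Realize $\Gamma$ as a lattice in $G=PSL(2,\R)$, and fix $o\in\X$ and $z_*\in\Hyp^2$. It follows that in $H^2(\Gamma;\R)$
\begin{equation}\label{e:toledo}
\big[c(\rho(\gamma_0)o,\rho(\gamma_1)o,\rho(\gamma_2)o)\big]=\tau\,\big[A(\gamma_0z_*,\gamma_1z_*,\gamma_2z_*)\big],\qquad|\tau|=\frac{|\eu(\rho)|}{|\chi(S)|}.
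\end{equation}
The number $\tau$ is the normalized Toledo invariant, so maximality agrees with the notion in \cite{DLP}. For the rest of the paper $\rho$ is maximal, and we orient $S$ so that $\tau=1$.

\begin{Lem}\label{l:irred}
No subgroup of finite index in $\Gamma$ preserves a non-zero isotropic subspace. No such subgroup preserves two mutually orthogonal subspaces that both contain positive vectors.
\end{Lem}
\begin{proof}
Maximality passes to subgroups of finite index, so we need only consider $\Gamma$. An invariant isotropic subspace gives a flat subbundle of the positive plane bundle. If it is a line, the Euler number is zero. If it is a plane, then $|\eu(\rho)|\leq|\chi(S)|/2$ by Milnor's inequality \cite{Mil}.

In the second case each subspace has positive index one, so its positive lines form a convex set. We may thus choose an equivariant family of positive lines in each. The positive plane bundle is then a sum of line bundles, and its Euler number is zero.
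\end{proof}

Write $\ori(a,b,c)\in\{0,\pm1\}$ for the orientation of a triple in $\partial\Gamma=\partial\Hyp^2$.

\begin{Prop}\label{p:smear}
There are an orbit $D\subset\partial\Gamma$ and equivariant maps $Z_n:D\to\X$ such that $m(Z_n(a))\to0$ for all $a\in D$, and
\[
c\big(Z_n(a),Z_n(b),Z_n(c)\big)\to\pi
\]
for all positively oriented triples $a,b,c\in D$.
\end{Prop}
\begin{proof}
A bounded fundamental domain gives an equivariant Borel map $q:\Hyp^2\to\Gamma$. Put $F(z)=\rho(q(z))o$ and $z'=q(z)z_*$. The difference $A(z_0,z_1,z_2)-A(z_0',z_1',z_2')$ is the coboundary of the signed area of the quadrilateral $z_0z_1z_1'z_0'$. Together with (\ref{e:toledo}), this gives
\[
c(Fz_0,Fz_1,Fz_2)-A(z_0,z_1,z_2)=\beta(z_0,z_1)+\beta(z_1,z_2)+\beta(z_2,z_0),
\]
where $\beta$ is Borel, antisymmetric, $\Gamma$-invariant, and bounded on pairs at bounded distance. The average of $\beta$ over $\Gamma\backslash G$ is antisymmetric and $G$-invariant. It vanishes, as any two points are exchanged by an element of $G$. So, for the invariant probability measure,
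\begin{equation}\label{e:smear}
\int_{\Gamma\backslash G}c(Fgz_0,Fgz_1,Fgz_2)\,dg=A(z_0,z_1,z_2).
\end{equation}

Let $r_n\in\Hyp^2$ converge to $r\in\partial\Hyp^2$. Put $W_n(g)=F(gr_n)$ and
\[
d_n(g_0,g_1,g_2)=\pi-\ori(g_0r,g_1r,g_2r)\,c\big(W_n(g_0),W_n(g_1),W_n(g_2)\big)\in(0,2\pi).
\]
By (\ref{e:smear}), the average of $d_n(g,gh_1,gh_2)$ over $g$ is $\pi-\ori(r,h_1r,h_2r)A(r_n,h_1r_n,h_2r_n)$. This tends to zero for almost all $(h_1,h_2)$, because ideal triangles have area $\pi$. By dominated convergence, $d_n\to0$ in $L^1_{loc}(G^3)$.

Suppose that $g_1r,\dots,g_Nr$ are distinct and in cyclic order, and write $W_i=W_n(g_i)$. With indices taken modulo $N$,
\[
\sum_{j=2}^{N-1}c(W_1,W_j,W_{j+1})=\sum_{i=1}^N\alpha(W_i,W_{i+1}).
\]
Hence (\ref{e:m}) gives
\[
\sum_{i=1}^Nm(W_n(g_i))\leq2\pi+\sum_{i<j<k}d_n(g_i,g_j,g_k).
\]
This inequality is symmetric in the $g_i$, so it holds almost everywhere on $G^N$. Averaging over $\mathcal K^N$, for $\mathcal K\subset G$ compact of positive measure, shows that the mean of $m\circ W_n$ on $\mathcal K$ has upper limit at most $2\pi/N$. As $N$ is arbitrary, $m\circ W_n\to0$ in $L^1_{loc}(G)$.

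Pass to a subsequence along which both convergences hold almost everywhere. As $\Gamma$ is countable, almost every $(g_1,\dots,g_4)\in G^4$ has the following properties. The points $\gamma g_ir$ are pairwise distinct, $m(W_n(\gamma g_i))\to0$, and $d_n(\gamma g_i,\gamma'g_j,\gamma''g_k)\to0$ whenever $i,j,k$ are distinct. Fix such a quadruple, and put $Z_n(\gamma g_ir)=W_n(\gamma g_i)$ and $D=\Gamma g_1r$.

Let $a,b,c\in D$ be positively oriented, and abbreviate $c(Z_n(\cdot),Z_n(\cdot),Z_n(\cdot))$ to $[\cdot\cdot\cdot]$. Choose $x,y,z$ in the second, third and fourth orbits so that $a,x,b,y,c,z$ are in cyclic order. The two triangulations of this hexagon give
\[
[abc]+[axb]+[byc]+[cza]=[xyz]+[zax]+[xby]+[ycz].
\]
Each triple on the right meets three different orbits, so the right hand side tends to $4\pi$. Each term on the left is less than $\pi$. Therefore $[abc]\to\pi$.
\end{proof}

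\section{The invariant circle}\label{s:circle}

Fix a non-principal ultrafilter $\omega$ on ${\mathbb N}$, and let $E^\omega=\R^2\oplus\Hil^\omega$ be the Hilbert ultrapower of $E$. Every bounded sequence in $E$ defines a vector of $E^\omega$, its $\omega$-limit, and $\rho$ extends to $E^\omega$. We have an invariant orthogonal splitting
\begin{equation}\label{e:ultra}
E^\omega=E\oplus N,
\end{equation}
where $N\subset\Hil^\omega$ is negative definite. In particular, the extended representation is maximal, so that Lemma \ref{l:irred} applies to it.

\begin{Prop}\label{p:rays}
After $\rho$ is multiplied by a homomorphism $\Gamma\to\{\pm1\}$, there is an equivariant family of null rays
\[
\xi_a=(\cos\theta_a,\sin\theta_a)+u_a\in E^\omega,\qquad a\in D,
\]
such that $\la\xi_a,\xi_b\ra\leq0$ for all $a,b$, and $a\mapsto\theta_a$ weakly preserves the cyclic order.
\end{Prop}
\begin{proof}
Let $Z(a)$ be the $\omega$-limit of $Z_n(a)$. It has $|\zeta|=1$, so by (\ref{e:shilov}) it spans the complexification of a real null line $\ell_a$. The lines $\ell_a$ depend equivariantly on $a$.

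Join two of these lines by an edge if they are not orthogonal. We claim that this graph is connected. Its isolated vertices span an invariant isotropic subspace, so there are none by Lemma \ref{l:irred}. Each component therefore spans a subspace containing a positive vector, and these subspaces are mutually orthogonal. So there are at most two components, and Lemma \ref{l:irred} excludes two.

Let $\alpha_{ab}\in[-\pi,\pi]$ be the $\omega$-limit of $\alpha(Z_n(a),Z_n(b))$. Order $D$ linearly, starting from a point $a_0$. Let $\theta_{a_0}$ be the angle $\phi$ of $Z(a_0)$ in (\ref{e:shilov}), and for $b>a_0$ put $\theta_b=\theta_{a_0}+\pi-\alpha_{a_0b}$. Since $\alpha_{a_0a}+\alpha_{ab}+\alpha_{ba_0}=\pi$ for $a_0<a<b$, we obtain
\[
\alpha_{ab}=\pi-(\theta_b-\theta_a)\qquad\mbox{for all }a<b .
\]
Thus $0\leq\theta_b-\theta_a\leq2\pi$, which is the claim on the cyclic order. Moreover, the vectors $\xi_a=e^{-i\theta_a}Z(a)/\sqrt2$ satisfy
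\[
h(\xi_a,\xi_b)=-\tfrac12\,|h(Z(a),Z(b))|\leq0 .
\]
Each $\xi_a$ is a complex multiple of a real vector, and $\xi_{a_0}$ is real. If $\xi_a$ is real and $\ell_b$ is not orthogonal to $\ell_a$, the last formula shows that $\xi_b$ is real. By connectedness all the $\xi_a$ are real, and then (\ref{e:shilov}) shows that they have the stated form.

Again by connectedness, a choice of rays in the lines $\ell_a$ with non-positive products is unique up to one overall sign. So each $\rho(\gamma)$ sends $\xi_a$ to the ray $\pm\xi_{\gamma a}$, with a sign that depends only on $\gamma$. This sign is the required homomorphism.
\end{proof}

\begin{Prop}\label{p:circle}
The rays $\xi_a$ lie on a $\Gamma$-invariant admissible circle $\Lambda\subset E^\omega$.
\end{Prop}
\begin{proof}
By (\ref{e:pair}), the closure $\Lambda_0$ of $\{\xi_a\}$ is the graph of a $1$-Lipschitz map defined on a closed subset of $S^1$. This subset is infinite, by Lemma \ref{l:irred}. Call its complementary intervals {\it gaps}. Extending the map by a geodesic over each gap places $\Lambda_0$ in a non-positive circle. Elements of $O^+(2,\infty)$ carry non-positive circles to non-positive circles and preserve their orientation, since $\X$ is connected. So $\Gamma$ permutes the gaps.

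As $D$ is dense, each gap is the jump of the monotone map $a\mapsto\theta_a$ at a single point of $\partial\Gamma$. Its stabilizer fixes this point, and so is trivial or cyclic. It suffices to find, over one gap in each orbit, an arc with non-positive products which joins the two end rays $\xi^-,\xi^+$ and is invariant under the stabilizer. The translates of these arcs then complete $\Lambda_0$ to an invariant $1$-Lipschitz graph.

Suppose first that $\la\xi^-,\xi^+\ra=0$. If the gap had length at least $\pi$, the map would be isometric over the complementary arc, and $\xi^-$ would be orthogonal to $\Lambda_0$. The radical of the closed span of $\Lambda_0$ would then be a non-zero invariant isotropic subspace, contrary to Lemma \ref{l:irred}. So the gap is shorter than $\pi$, and the positive combinations of $\xi^-$ and $\xi^+$ form the required arc.

Otherwise, scale the end vectors so that $\la\xi^-,\xi^+\ra=-1$. Their orthogonal complement $W$ has positive index one. A generator $g$ of the stabilizer fixes a point in the hyperbolic space of $W$ or in its boundary, so it has an eigenvector $w\in W$ with $\la w,w\ra\geq0$. Consider the null vectors
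\[
\xi(s)=\xi^-+s\,w+\tfrac12s^2\la w,w\ra\,\xi^+,\qquad s\in\R,
\]
which satisfy $\la\xi(s),\xi(s')\ra=-\frac12(s-s')^2\la w,w\ra$. If $\la w,w\ra>0$, add the ray $\xi^+$. If $\la w,w\ra=0$, add $\xi^+$ and the rays $\pm w+t\xi^+$ for $t\geq0$. In both cases we obtain a $g$-invariant non-positive circle through $\xi^-$ and $\xi^+$. As $g$ preserves its orientation and fixes both rays, the arc over the gap is $g$-invariant.

Finally, if $\xi$ and $-\xi$ both lie in the resulting circle $\Lambda$, then $\xi$ is orthogonal to $\Lambda$. Such rays span an invariant isotropic subspace, so there are none.
\end{proof}

\section{Proof of Theorem \ref{t:1}}\label{s:proof}

Let $M\subset E^\omega$ be the complete maximal surface bounded by $\Lambda$, given by Theorem \ref{t:2}. By uniqueness it is $\Gamma$-invariant.

\begin{Prop}\label{p:cocompact}
$\Gamma$ acts on $M$ freely, properly discontinuously and cocompactly.
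\end{Prop}
\begin{proof}
The surface $M$ is conformal to the plane or the disc, and $\Gamma$ acts by holomorphic automorphisms. The tangent planes give an equivariant map $M\to\X$. So the equivariant bundle $TM$, pulled back to $S$, has Euler number $\eu(\rho)=\pm\chi(S)$. If $M$ were the plane, the action would be complex affine and this bundle would be a flat complex line bundle, with Euler number zero. Thus $M$ is the disc, and $\Gamma\to PSL(2,\R)$ has extremal Euler number. By Goldman's theorem \cite{Gol}, it is an isomorphism onto a cocompact lattice.
\end{proof}

Call a non-trivial closed arc of $\Lambda$ a {\it segment} if it lies in an isotropic plane. If two distinct points of $\Lambda$ are orthogonal, then by (\ref{e:pair}) and admissibility the shorter arc between them is a segment, consisting of their positive combinations. Hence:
\begin{enumerate}
\item[(S1)] For $v\in\Lambda$, the set $\Lambda\cap v^\perp$ is $\{v\}$ or the union of one or two segments issuing from $v$. It is a proper connected subset of $\Lambda$.
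\item[(S2)] $\Lambda$ is not a finite union of segments.
\end{enumerate}
Indeed, if (S2) failed, then $\Lambda$ would have at least one corner, by admissibility. The corners would form a finite invariant set, contrary to Lemma \ref{l:irred}.

The Cartan decomposition writes each $g\in O(2,\infty)$ as
\begin{equation}\label{e:cartan}
g=\sigma_1\la\cdot,\eta_1\ra\,\eta_1'+\sigma_2\la\cdot,\eta_2\ra\,\eta_2'+R,\qquad\sigma_1\geq\sigma_2\geq1\geq\|R\| ,
\end{equation}
where $\eta_1,\eta_2$ and $\eta_1',\eta_2'$ are bases of isotropic planes, orthonormal for the Hilbert product. Here $\sigma_1=\|g\|=\|g^{-1}\|$ and $\sigma_1\sigma_2=\|\wedge^2g\|$.

\begin{Prop}\label{p:limit}
Let $\gamma_n$ leave every finite subset of $\Gamma$, and put $g_n=\rho(\gamma_n)$. Along a subsequence, $g_n/\|g_n\|$ converges strongly to a positive multiple of $x\mapsto-\la x,v\ra\,a$, for some $a,v\in\Lambda$. Moreover, $\sigma_1(g_n)/\sigma_2(g_n)\to\infty$.
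\end{Prop}
\begin{proof}
Since $M$ is a graph and the action on it is proper, $\|g_n\|\to\infty$. The maps $g_n/\|g_n\|$ are equicontinuous on $\Lambda$ and take values in the compact set $[0,2]\cdot\Lambda$, so a subsequence converges uniformly on $\Lambda$. The closed span of $\Lambda$ contains $M$, and hence a positive plane. It therefore has a negative definite invariant complement, on which $\rho$ is bounded. So $g_n/\|g_n\|$ converges strongly to an operator $L$ that vanishes on this complement. We may assume that $g_n^{-1}/\|g_n\|$ also converges, to $L'$, and then $\la Lx,y\ra=\la x,L'y\ra$. Both operators have isotropic range.

Put $\kappa'=\kappa(\Lambda)/\sqrt2$. By Lemma \ref{l:sphere}(a), every null vector $\eta$ with $|\eta|=1$ has $|\la\xi,\eta\ra|\geq\kappa'$ for some $\xi\in\Lambda$. Apply this to $\eta_1$ in (\ref{e:cartan}), and then to a unit combination of $\eta_1,\eta_2$ orthogonal to the resulting $\xi$. We obtain $\xi,\xi'\in\Lambda$, depending on $n$, such that
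\begin{equation}\label{e:detect}
|g_n\xi|\geq\kappa'\sigma_1-C,\qquad\qquad|g_n\xi\wedge g_n\xi'|\geq\kappa'^2\sigma_1\sigma_2-C\sigma_1 .
\end{equation}
The first inequality shows that $L\neq0$.

Suppose that $L$ has rank two. As $L$ sends each point of $\Lambda$ to a non-negative multiple of a point of $\Lambda$, its range meets $\Lambda$ in a segment $I$, with ends $a$ and $b$ say. Then $L\xi=s(\xi)a+t(\xi)b$, with $s,t\geq0$ on $\Lambda$. The functionals $s$ and $t$ are products with non-zero vectors in the range of $L'$. These vectors are null, so by Lemma \ref{l:sphere}(b) they are multiples of points of $\Lambda$. By (S1), the zero sets of $s$ and $t$ on $\Lambda$ are connected, and each is a point or a union of segments.

The rest of $\Lambda$ consists of at most two open arcs. If $J$ is a compact subarc of one of them, then $g_nJ$ lies in $I$ for large $n$, because the interior of $I$ is open in $\Lambda$. So $J$ is a segment, and hence so is the closure of each of these arcs. This contradicts (S2).

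Thus $L$ has rank one, and Lemma \ref{l:sphere}(b) shows that it has the stated form. The second inequality in (\ref{e:detect}) then forces $\sigma_2/\sigma_1\to0$ along the subsequence. As every subsequence has a further subsequence of this kind, the whole sequence $\sigma_1/\sigma_2$ tends to infinity.
\end{proof}

\begin{Prop}\label{p:boundary}
Every $a\in\Lambda$ occurs in Proposition \ref{p:limit} for some sequence $\gamma_n$. The circle $\Lambda$ contains no segment and lies in $E$, and $b\mapsto\xi_b$ extends to an equivariant homeomorphism $\xi:\partial\Gamma\to\Lambda$.
\end{Prop}
\begin{proof}
Take points of $M$ whose rays converge to $a$. By cocompactness we may write them as $\rho(\gamma_n)y_n$ with $y_n\to y\in M$. For the limit $L$ of Proposition \ref{p:limit} we have $Ly\neq0$, since $\la y,v\ra<0$ by Proposition \ref{p:height}. So $Ly$ spans the ray $a$, which proves the first claim. As $\rho$ is bounded on the summand $N$ in (\ref{e:ultra}), we have $Ly\in E$. Thus $\Lambda\subset E$.

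On the open arc $\Lambda\setminus v^\perp$, the maps $\rho(\gamma_n)$ converge locally uniformly to $a$. If $a$ were interior to a segment, this arc would be the interior of a segment, as in the previous proof. By (S1), this contradicts (S2). So there are no segments, and distinct points of $\Lambda$ have negative product.

It follows that $\rho(\gamma_n)\to a$ on $\Lambda\setminus\{v\}$. Every orbit in $\Lambda$ has more than one point, and so accumulates at every $a$. In particular, the monotone map $b\mapsto\xi_b$ has dense image, so it extends to a continuous, monotone, equivariant surjection $\xi:\partial\Gamma\to\Lambda$. The set where $\xi$ is locally constant is an open, invariant, proper subset of $\partial\Gamma$. It is therefore empty, and $\xi$ is a homeomorphism.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem \ref{t:1}]
Since $\Lambda\subset E$, Proposition \ref{p:height} gives $M\subset\Hyp^{2,\infty}\subset E$. Propositions \ref{p:cocompact} and \ref{p:boundary} then give (ii) and the first part of (i).

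Let $M'$ be a complete maximal surface that is preserved up to sign, and put $\Lambda'=\partial M'$. As at the end of the proof of Proposition \ref{p:circle}, $\Lambda'$ is admissible. Given $a\in\Lambda$, take $\gamma_n$ and $v$ as in Proposition \ref{p:boundary}. By Lemma \ref{l:sphere}(a), some $\xi'\in\Lambda'$ has $\la\xi',v\ra\neq0$. The lines through $\rho(\gamma_n)\xi'$ converge to the line through $a$, so exactly one of $\pm a$ lies in $\Lambda'$. The sign is constant, because $\Lambda$ is connected. Both circles are graphs over $S^1$, so $\Lambda'=\pm\Lambda$, and $M'=\pm M$ by Theorem \ref{t:2}.

For (iii), we claim that there is $c_0>0$ such that
\begin{equation}\label{e:mult}
\|\rho(\gamma\delta)\|\geq c_0\|\rho(\gamma)\|\,\|\rho(\delta)\|\qquad\mbox{whenever }|\gamma\delta|=|\gamma|+|\delta| .
\end{equation}
Suppose that the ratio tends to zero along a sequence $(\gamma_n,\delta_n)$. Then both $|\gamma_n|$ and $|\delta_n|$ tend to infinity. The geodesic from $\gamma_n^{-1}$ to $\delta_n$ passes through the identity, so we may assume that $\gamma_n^{-1}\to b'$ and $\delta_n\to b$ in $\partial\Gamma$, with $b\neq b'$.

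Let $L_\gamma$ and $L_\delta$ be the limits given by Proposition \ref{p:limit}. As $\xi$ conjugates the actions on $\partial\Gamma$ and $\Lambda$, the range of $L_\delta$ is spanned by $\xi(b)$ and the kernel of $L_\gamma$ is $\xi(b')^\perp$. By (ii), $L_\gamma L_\delta\neq0$. But this is the strong limit of $\rho(\gamma_n\delta_n)/(\|\rho(\gamma_n)\|\,\|\rho(\delta_n)\|)$, whose norm tends to zero. This contradiction proves (\ref{e:mult}).

Put
\[
\Phi(\gamma)=\log\frac{\sigma_1(\rho(\gamma))}{\sigma_2(\rho(\gamma))}=2\log\|\rho(\gamma)\|-\log\|\wedge^2\rho(\gamma)\|\geq0 .
\]
By (\ref{e:mult}) and submultiplicativity of the norm, $\Phi(\gamma\delta)\geq\Phi(\gamma)+\Phi(\delta)-C_0$ whenever $|\gamma\delta|=|\gamma|+|\delta|$, for some $C_0>0$. By Proposition \ref{p:limit} there is an integer $k$ with $\Phi(\gamma)\geq C_0+1$ for $|\gamma|\geq k$. Cutting a geodesic word into blocks of length $k$ gives $\Phi(\gamma)\geq|\gamma|/k-C$. The distance from a base point $o$ to $\rho(\gamma)o$ in $\X$ is comparable to $\log\sigma_1(\rho(\gamma))\geq\Phi(\gamma)$, up to an additive constant. This proves (iii).

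For the converse, a complete spacelike surface is diffeomorphic to $\R^2$ by Proposition \ref{p:graph}. The action is free, as $\Gamma$ is torsion-free, and the quotient is a closed surface homotopy equivalent to $S$. Its tangent bundle is the positive plane bundle of $\rho$, so $|\eu(\rho)|=|\chi(S)|$.
\end{proof}

\begin{Note}
In \cite{DLP} the target is the projective group. A representation of $\Gamma$ in $O^+(2,\infty)/\{\pm1\}$ lifts to $O^+(2,\infty)$ on a subgroup of index two. By the uniqueness in (i), Theorem \ref{t:1} therefore holds for these representations too, with $M$ and $\Lambda$ replaced by their images in projective space.
\end{Note}

\end{document}
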